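\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sur}{sur}
\DeclareMathOperator{\tv}{tv}

\begin{document}

\title[On the density of stable hypersurfaces]{On the density of stable hypersurfaces in symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is known that a hypersurface in a symplectic manifold need not be a smooth limit of stable hypersurfaces. We prove that every closed coorientable hypersurface is a $\mathcal{C}^{s}$-limit of stable ones for all $s<2$. This holds in every dimension and for every symplectic form, and it fails for $s=2$. It follows that stable Hamiltonian structures satisfy an existence $h$-principle in every cohomology class.
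\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Among the hypersurfaces of a symplectic manifold, those of contact type are the best understood. A Liouville vector field pushes such a hypersurface off itself without changing its characteristic foliation, which makes it possible to stretch the neck along it. However, these hypersurfaces are scarce. If the symplectic form is not exact on a hypersurface, then no isotopic hypersurface is of contact type.

Stable hypersurfaces, introduced by Hofer and Zehnder \cite{HZ}, keep the useful property and drop exactness. A closed hypersurface $C\subset(M,\Omega)$ is stable if it carries a one-form $\lambda$ such that
\[
\lambda(X)\neq0\qquad\text{and}\qquad\iota_{X}d\lambda=0
\]
for all nonzero vectors $X$ tangent to its characteristic foliation. Equivalently, $C$ has a tubular neighborhood whose slices all have the same characteristic foliation \cite{CM}. Stability is the hypothesis under which the compactness theorem of symplectic field theory holds \cite{BEHWZ},\cite{CM}.

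\vspace{0.2cm}

This paper is about the density problem for stable hypersurfaces: can an arbitrary hypersurface be approximated by stable ones, and in which topology? The existing results are of two kinds.
\begin{itemize}
\item In fine topologies, stability is restrictive. It is not an open condition, by Cieliebak, Frauenfelder and Paternain \cite{CFP}, and in dimension four it is not generic, by Cardona \cite{Ca}. Cardona and Gironella \cite{CG} proved that stable hypersurfaces are not $\mathcal{C}^{3}$-dense in any isotopy class when $\dim M\geq8$.
\item On an abstract manifold, stable Hamiltonian structures are plentiful. Cieliebak and Volkov \cite{CV} constructed them in every cohomology class on closed oriented three-manifolds. Massot, Niederkr\"uger and Wendl \cite{MNW} treated rational classes on contact manifolds of higher dimension. These constructions do not provide an embedding in a given symplectic manifold.
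\end{itemize}
To our knowledge, it has remained open whether stable hypersurfaces are $\mathcal{C}^{0}$-dense, and even whether every isotopy class contains one. We answer both questions affirmatively, and we find the exact regularity at which density breaks down. A stable hypersurface is always coorientable, so this assumption cannot be avoided. In the statement, graphs are taken in a fixed tubular neighborhood (see Thm.~\ref{thm:main}).

\begin{main}
Let $C\subset(M,\Omega)$ be a closed coorientable hypersurface. For all large integers $k$ there is a function $h_k\in C^{\infty}(C)$ whose graph is stable, with
\[
\|h_k\|_{\mathcal{C}^{l}}=O\big(k^{l/2-1}\big)\qquad\text{for every integer }l\geq0.
\]
In particular, $C$ is a limit of stable hypersurfaces in the H\"older topology $\mathcal{C}^{s}$, for every $s<2$.
\end{main}

Our starting point is the work of Geudens \cite{Ge} on coisotropic deformations with fixed characteristic foliation, from which we take two ideas. The first is that such deformations come from one-forms $\beta$ with basic differential, through the path of presymplectic forms $\omega+t\,d\beta$. We apply this in codimension two. On a piece of hypersurface swept out by such a deformation, the form $\beta$ can be cut off while its differential stays basic. This lets us glue local solutions of the equation $\iota_Xd\lambda=0$. The second idea is to deform the presymplectic form on a fixed manifold, and to return to submanifolds only at the end, by a Moser argument in the Gotay local model.

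The local solutions come from Donaldson's approximately holomorphic sections \cite{D96},\cite{Au97}. Odd-dimensional versions of that theory were developed in \cite{IMP},\cite{IM}. Giroux and Mohsen used the argument of such a section to construct open books on contact manifolds \cite{Gi}. The construction in \cite{MNW}, which obtains basic two-forms from Donaldson-type contact submanifolds, is the closest precursor of ours. Here no contact structure is available. We rescale only in the directions transverse to the foliation, and we compare sections of two line bundles whose curvatures differ by a small exact form with a large primitive.

\bigskip

\textbf{Overview of the paper.}

Section~\ref{sec:one} recalls the normal form around a hypersurface and explains the gluing principle. It also introduces the rescaled coordinates in which all estimates are made.

\vspace{0.2cm}

In Section~\ref{sec:two}, we construct the two line bundles and a supply of uniformly transverse sections. We then write down a two-form and a one-form $\lambda$ on the total space of a sum of these bundles. On a suitable class of submanifolds, $d\lambda$ is basic (see Prop.~\ref{prop:model}).

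\vspace{0.2cm}

Section~\ref{sec:three} proves the Main Theorem. We move the zero section to a submanifold of that class, and we realize the resulting two-form on a graph over $C$.

\vspace{0.2cm}

Section~\ref{sec:four} deduces the existence $h$-principle for stable Hamiltonian structures, along with a density result for stationary Euler flows. It also shows that the Main Theorem is false for $s=2$, in every dimension at least four. The transversality argument is carried out in the Appendix.

\section{Background and setup}\label{sec:one}

We first reduce the problem to one about two-forms on a fixed manifold. We then relate it to deformations with fixed characteristic foliation, and we fix our conventions for estimates.

\subsection{Hypersurfaces and Hamiltonian structures}

\begin{defi}
A \textbf{Hamiltonian structure} on a closed oriented manifold $C^{2n+1}$ is a closed two-form $\omega$ of rank $2n$. Its kernel defines the \textbf{characteristic foliation} $\F$. We call $\omega$ \textbf{stabilizable} if there is a one-form $\lambda$, nowhere zero on $T\F$, such that $T\F\subset\ker d\lambda$. The pair $(\omega,\lambda)$ is then a \textbf{stable Hamiltonian structure}.
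\end{defi}

A closed cooriented hypersurface $C\subset(M^{2n+2},\Omega)$ inherits the Hamiltonian structure $\omega=\Omega|_C$, and it is stable exactly when $\omega$ is stabilizable. Curves in surfaces are always stable, so we assume that $n\geq1$. We fix the following data once and for all.

\vspace{0.2cm}
\noindent\fbox{\parbox{0.96\textwidth}{
\begin{itemize}
\item $X$ is a nowhere zero vector field spanning $T\F$.
\item $\alpha$ is a one-form with $\alpha(X)=1$, and $\xi:=\ker\alpha$.
\item $J$ is an $\omega$-compatible complex structure on $\xi$, extended by $JX=0$.
\end{itemize}}}
\vspace{0.2cm}

By Gotay's theorem \cite{Go}, a neighborhood of $C$ is symplectomorphic to
\begin{equation}\label{eq:gotay}
\big(C\times(-t_0,t_0),\ \omega+d(t\alpha)\big).
\end{equation}
The graph of a small function $h$ carries the Hamiltonian structure $\omega+d(h\alpha)$. Our task is to make this form stabilizable.

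\subsection{Stability and deformations with fixed foliation}

Let $(P,\omega_P)$ be a compact coisotropic submanifold with its presymplectic form. Geudens showed that a leafwise one-form is tangent to a deformation of $P$ with fixed characteristic foliation exactly when it extends to a one-form $\beta$ with $d\beta$ basic, i.e. $\ker\omega_P\subset\ker d\beta$. See \cite[Lemmas~2.6, 2.12 and Thm.~3.5]{Ge}. In his terminology, a hypersurface is stable exactly when it has a nowhere vanishing first order deformation with fixed foliation.

In general, multiplying $\beta$ by a cutoff function destroys the condition on $d\beta$. The next example describes a situation where it does not.

\begin{ex}\label{ex:neck}
Suppose that $\ker\omega_P$ has rank two, that $d\beta$ is basic, and that $\beta$ is nowhere zero on $\ker\omega_P$. For small $\rho$, the forms $\omega_P+\rho\,d\beta$ have the same kernel. They fit together into the two-form
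\[
\omega_P+d(\rho\beta)\qquad\text{on }P\times(-\epsilon,\epsilon),
\]
whose kernel is the line field $\ker\omega_P\cap\ker\beta$. Contraction with this line field kills $d\rho$, $\beta$ and $d\beta$. Hence $d(\chi(\rho)\beta)$ is basic for every function $\chi$.
\end{ex}

We will create many such necks in $C$. They intersect each other when $n\geq2$, and Prop.~\ref{prop:model} is a version of Ex.~\ref{ex:neck} which allows for this.

\subsection{Rescaling transverse to the foliation}\label{subsec:rescale}

A \textbf{box} is a chart $U=B\times(a,b)$ on $C$, with $B\subset\R^{2n}$ an open ball and with coordinates $(x,\tau)$, in which $X=\partial_\tau$ and $\omega$ is the standard form $\omega_0$ of $\R^{2n}$. We fix finitely many boxes, each relatively compact in a larger one. In each of them we fix a compact set $K=B'\times[a',b']$, in such a way that these sets cover $C$.

From now on, almost all objects depend on a large integer $k$, which we usually omit from the notation. The \textbf{rescaled coordinates} on a box are
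\[
(y,\tau):=(\sqrt{k}\,x,\tau).
\]
Transition maps between boxes are locally of the form $(x,\tau)\mapsto(\phi(x),\tau+f(x))$. In rescaled coordinates, their derivatives of any positive order are therefore bounded independently of $k$.

\begin{defi}
A $k$-dependent tensor field on $C$ is \textbf{bounded} if, for every $l$, its components in the rescaled coordinates have $\mathcal{C}^{l}$-norms bounded independently of $k$. It is \textbf{negligible} if all these norms tend to zero as $k\to\infty$. If there is an additional parameter, we require uniformity in that parameter.
\end{defi}

Pointwise norms are taken with respect to the metric
\[
g_k:=\alpha\otimes\alpha+k\,\omega(\cdot,J\cdot),
\]
which is uniformly equivalent to the Euclidean metric of the rescaled coordinates. The tensors $X$, $\alpha$, $k\omega$ and $g_k$ are bounded. Since $dx=k^{-1/2}dy$, the following become bounded after multiplication by $\sqrt{k}$:
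\begin{itemize}
\item any fixed one-form vanishing on $X$, such as $\alpha-d\tau$ on a box,
\item any fixed two-form, such as $d\alpha$.
\end{itemize}

We will use two standard facts. Boundedness is preserved by tensor operations and by $d$, and also by inversion provided the inverse has uniformly bounded norm. Next, consider the flow of a bounded time-dependent vector field over a fixed time interval. By Gronwall's inequality, the flow and its inverse have uniformly bounded derivatives of every positive order. Hence they preserve boundedness and negligibility.

\section{Line bundles and one-forms with basic differential}\label{sec:two}

This section constructs the candidate for the stabilizing form. It lives on the total space of a vector bundle over $C$, and it is the sum of $m\alpha$ and a bounded one-form. Here and below,
\[
m:=k^{1/4}.
\]
All that matters about this choice is that $m\to\infty$ and $m/\sqrt{k}\to0$.

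\subsection{Two line bundles and their sections}

\begin{lemma}\label{lem:bundles}
There are Hermitian line bundles $L^{+},L^{-}$ over $C$, with unitary connections of curvature $-iF^{\pm}$, such that:
\begin{enumerate}[i)]
\item $F^{+}-F^{-}=m\,d\alpha$, and the forms $F^{\pm}-k\omega$ are negligible.
\item Over each box, $L^{\pm}$ has a unitary trivialization in which
\[
\nabla=d-i\big(\tfrac12\omega_0(y,dy)+b^{\pm}\big),
\]
where $b^{\pm}$ is a negligible one-form.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix closed two-forms $\zeta_j$ representing a basis of the lattice of classes with periods in $2\pi\mathbb{Z}$. For each $k$, choose $c_j\in[0,1)$ such that the class of $F^{-}:=k\omega-\sum c_j\zeta_j$ lies in this lattice. Put $F^{+}:=F^{-}+m\,d\alpha$. Then line bundles with these curvatures exist, and $i)$ holds.

On a box, write $\zeta_j=db_j$. Subtracting an exact form, we may assume that $b_j(X)=0$. The forms $b^{-}:=-\sum c_jb_j$ and $b^{+}:=b^{-}+m(\alpha-d\tau)$ are negligible, and $\frac12\omega_0(y,dy)+b^{\pm}$ is a primitive of $F^{\pm}$. Since the box is contractible, this gives $ii)$.
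\end{proof}

For a section $s$ of $L^{\pm}$, or of a sum of such bundles, let $\nabla_\xi s$ be the restriction of $\nabla s$ to $\xi$. We denote its $J$-antilinear part by $\bar\partial s$.

\begin{defi}
A section $s$, defined for all large $k$, is \textbf{admissible} if $\sup|\bar\partial s|\to0$, and if $s$ and each of its iterated covariant derivatives along the rescaled coordinate fields are bounded in norm independently of $k$.
\end{defi}

For a linear map $T$ between Euclidean spaces, put $\sur(T):=\min_{|w|=1}|T^{*}w|$. This number is $1$-Lipschitz in $T$. It is positive exactly when $T$ is onto, in which case $T$ has a right inverse of norm $1/\sur(T)$. We measure transversality to the zero section by the function
\[
\tv(s):=|s|+\sur(\nabla_\xi s).
\]

We take $n+1$ copies of each line bundle. That is, we set
\[
\mathcal{I}:=\{+,-\}\times\{0,\ldots,n\},\qquad L_{(\pm,l)}:=L^{\pm},\qquad E:=\bigoplus_{i\in\mathcal{I}}L_i,
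\]
and we write $-iF_j$ for the curvature of $L_j$. For $I\subset\mathcal{I}$, the component of a section $s$ of $E$ in $E_I:=\bigoplus_{i\in I}L_i$ is denoted by $s_I$.

\begin{prop}\label{prop:sections}
There are a constant $\eta\in(0,1)$ and an admissible section $s$ of $E$ such that, for all large $k$, we have $|s|\leq\frac12$ and
\[
\tv(s_I)\geq\eta\quad\text{on }C,\qquad\text{for every nonempty }I\subset\mathcal{I}.
\]
\end{prop}

The proof adapts the argument of Donaldson and Auroux to our rescaling, and is given in the Appendix. Since $\xi$ has real rank $2n$, the proposition implies that no $n+1$ components of $s$ have a common zero.

\subsection{A two-form on the total space}

We write points of $E$ as $v=(v_i)$, and we work on the open unit disc bundle $DE$. Forms on $C$ are pulled back to $E$ without change of notation. The connection splits $TE=TC\oplus E$. This gives a metric on $E$, as well as a hyperplane field with a complex structure,
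\[
\wt\xi:=\ker\alpha=\xi\oplus E,\qquad\wt J:=J\oplus\sqrt{-1}.
\]

For a point $q\in\sqrt{k}B$, consider the unit section $e_q:=\exp\big(\frac{i}{2}\omega_0(q,y)\big)$ in a trivialization from Lemma~\ref{lem:bundles}. It satisfies
\begin{equation}\label{eq:frame}
\nabla e_q=-i\big(\tfrac12\omega_0(y-q,dy)+b^{\pm}\big)e_q.
\end{equation}
Over the sets $\{|y-q|<1\}$, these frames give charts on $DE$ in which the connection forms are bounded. Hence the transition maps have uniformly bounded derivatives. We define bounded tensor fields on $DE$ using these charts. The facts in \S\ref{subsec:rescale} remain valid, and admissible sections have bounded components in these charts.

Put $\rho_i:=\frac12|v_i|^{2}$. On $\{v_i\neq0\}$, let $\theta_i$ be the angular form of the connection on $L_i$. It vanishes on horizontal vectors, it equals $d\arg v_i$ on the fibers, and $d\theta_i=-F_i$. The form $\rho_i\theta_i$ is smooth and bounded on $DE$. We define
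\[
\wt\omega:=k\omega+\sum_{i\in\mathcal{I}}d(\rho_i\theta_i).
\]

Call a real subspace $W$ of a fiber of $\wt\xi$ \textbf{nearly complex} if $\operatorname{dist}(\wt Jw,W)\leq\frac1{20}|w|$ for all $w\in W$.

\begin{lemma}\label{lem:linear}
For large $k$, the following holds at each point of $DE$. If $W$ is nearly complex and $\varpi$ is a two-form with $|\varpi-\wt\omega|\leq\frac1{20}$ in operator norm, then $\varpi|_W$ is nondegenerate, with inverse of norm at most $6$.
\end{lemma}

\begin{proof}
The form $\wt\omega$ is the direct sum of $k\omega-\sum\rho_iF_i$ on $TC$ and the standard symplectic form on $E$. Since $\sum\rho_i\leq\frac12$ and $F_i-k\omega$ is negligible, for large $k$ we have $|\wt\omega|\leq2$ and $\wt\omega(w,\wt Jw)\geq\frac13|w|^{2}$ on $\wt\xi$. Given $w\in W$, let $w'$ be the orthogonal projection of $\wt Jw$ to $W$. Then $|w'|\leq|w|$ and
\[
\varpi(w,w')\geq\big(\tfrac13-\tfrac2{20}-\tfrac1{20}\big)|w|^{2}\geq\tfrac16|w|^{2}.\qedhere
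\]
\end{proof}

\subsection{Gluing the angular forms}

The one-form $m\alpha+\theta_{(+,0)}-\theta_{(-,0)}$ is closed, but it has poles. Near a pole of $\theta_{(\pm,l)}$, we switch to $\theta_{(\pm,l+1)}$. We also correct $\wt\omega$ slightly, so that each switch takes place along a neck as in Ex.~\ref{ex:neck}. This works on the following submanifolds.

\begin{defi}
Let $r_0>0$. A submanifold $P\subset DE$ is \textbf{$r_0$-adapted} if:
\begin{enumerate}[a)]
\item at each point of $P$ where $\rho_i<r_0$, the vertical plane $L_i\subset TE$ is tangent to $P$,
\item at each point of $P$ and for each sign, we have $\rho_{(\pm,l)}\geq r_0$ for some $l$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:model}
Fix $r_0>0$, independent of $k$. There are bounded one-forms $\gamma,A^{+},A^{-}$ on $DE$, with $|d\gamma|\leq\frac1{20}$, which have the following property. If $P$ is $r_0$-adapted and $V\in TP$ lies in the kernel of $(\wt\omega-d\gamma)|_P$, then
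\[
\iota_Vd\lambda=0,\qquad\text{where }\lambda:=m\alpha+A^{+}-A^{-}.
\]
\end{prop}

\begin{proof}
We make the same construction for both signs, and we drop the sign from the notation. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Given constants $0<\delta_0,\ldots,\delta_n<r_0/4$, put
\[
\chi_l:=\chi(\rho_l/\delta_l),\qquad f_l:=\rho_l\,\chi\big(\rho_l/(2\delta_l)\big).
\]
Both functions are supported in $\{\rho_l<r_0\}$. We denote their derivatives with respect to $\rho_l$ by a prime. Note that $f_l'=1$ wherever $\chi_l'\neq0$. Define smooth one-forms by descending induction:
\[
A_{n+1}:=0,\qquad A_l:=(1-\chi_l)\theta_l+\chi_lA_{l+1}.
\]
We set $A^{\pm}:=A_0$ and $\gamma^{\pm}:=\sum_lf_lA_{l+1}$, and finally $\gamma:=\gamma^{+}+\gamma^{-}$. These forms are bounded, provided the $\delta_l$ do not depend on $k$.

The form $A_{l+1}$ involves only $\delta_{l+1},\ldots,\delta_n$. Moreover, $|f_l|\leq4\delta_l$ and $|df_l|=O(\sqrt{\delta_l})$, because $|d\rho_l|=\sqrt{2\rho_l}$. Hence we can choose $\delta_n,\ldots,\delta_0$, in this order and independently of $k$, so small that $|d\gamma|\leq\frac1{20}$ and
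\[
c_l:=1+\chi_l'\sum_{j<l}f_j\,\chi_{j+1}\cdots\chi_{l-1}\geq\tfrac12\qquad\text{for all }l.
\]

Put $\omega':=\wt\omega-d\gamma$. The contribution of our chosen sign to $\omega'-k\omega$ is the differential of
\[
\sum_l(\rho_l\theta_l-f_lA_{l+1})=\sum_l\mu_l\theta_l,\qquad\mu_l:=\rho_l-(1-\chi_l)\sum_{j<l}f_j\,\chi_{j+1}\cdots\chi_{l-1}.
\]
Let $\Theta_l$ be the vector field rotating $L_l$. On $\{v_l\neq0\}$, let $R_l$ be the radial vector field of $L_l$ with $d\rho_l(R_l)=1$. Since the forms $d\theta_j$ are horizontal, contraction with $R_l$ differentiates the coefficients of the $\theta_j$ with respect to $\rho_l$. For $j<l$, this gives
\[
\iota_{R_l}dA_{j+1}=\chi_{j+1}\cdots\chi_{l-1}\,\chi_l'\,(A_{l+1}-\theta_l),
\]
whereas $\iota_{R_l}dA_{j+1}=0$ for $j\geq l$. We obtain
\begin{align}
\iota_{\Theta_l}\omega'&=-d\mu_l,\label{eq:angular}\\
\iota_{R_l}\omega'&=c_l\,(\theta_l-A_{l+1})\qquad\text{where }\chi_l'\neq0.\label{eq:radial}
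\end{align}
These identities are computed where all $v_i$ are nonzero, and they extend by continuity. Now let $V\in T_pP$ lie in the kernel of $\omega'|_P$.

\vspace{0.2cm}
\noindent\underline{Claim:} If $\rho_l(p)<r_0$, then $d\rho_l(V)=0$.

\vspace{0.1cm}
\noindent
We use induction on $l$. By a), the vector $\Theta_l(p)$ is tangent to $P$, so \eqref{eq:angular} gives
\[
0=d\mu_l(V)=c_l\,d\rho_l(V)+\sum_{j<l}\frac{\partial\mu_l}{\partial\rho_j}\,d\rho_j(V).
\]
If $\rho_j(p)\geq r_0$, then $\partial\mu_l/\partial\rho_j$ vanishes at $p$. Otherwise $d\rho_j(V)=0$, by the induction hypothesis. Since $c_l\neq0$, the claim follows.

\vspace{0.2cm}
The definition of $A_l$ gives $dA_l+F=d\chi_l\wedge(A_{l+1}-\theta_l)+\chi_l(dA_{l+1}+F)$. Therefore
\[
dA_0+F=\sum_{l=0}^{n}\chi_0\cdots\chi_{l-1}\,\chi_l'\,d\rho_l\wedge(A_{l+1}-\theta_l)+\chi_0\cdots\chi_nF.
\]
The last term vanishes at $p$, by b). If $\chi_l'(p)\neq0$, then $d\rho_l(V)=0$ by the claim. In that case $R_l(p)$ is also tangent to $P$, so $(A_{l+1}-\theta_l)(V)=0$ by \eqref{eq:radial}. This shows that $\iota_V(dA^{\pm}+F^{\pm})=0$. The proposition follows, since Lemma~\ref{lem:bundles} gives
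\[
d\lambda=(dA^{+}+F^{+})-(dA^{-}+F^{-}).\qedhere
\]
\end{proof}

\section{Density of stable hypersurfaces}\label{sec:three}

Two steps remain. We must deform the zero section of $E$ into an adapted submanifold, and we must turn the induced deformation of $k\omega$ into a deformation of the hypersurface $C\subset M$.

We begin with the second step. The argument is that of \cite[Lemma~3.4]{Ge}, which is based on work of Sch\"atz and Zambon. We need a version in which the kernel may move, and in which the conclusion holds along the entire path.

\begin{lemma}\label{lem:moser}
Let $\{\varpi_u\}_{0\leq u\leq1}$ be a continuous, piecewise smooth path of two-forms on $C$ such that
\[
\begin{cases}
\varpi_0=k\omega,\\
\partial_u\varpi_u=d\beta_u\ \text{for a piecewise smooth path of bounded one-forms }\beta_u,\\
\varpi_u|_\xi\ \text{is nondegenerate, and its inverse has uniformly bounded norm.}
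\end{cases}
\]
Then for large $k$ there are a diffeomorphism $\psi$ of $C$ and a bounded function $H$ such that
\[
\psi^{*}\big(k\omega+d(H\alpha)\big)=\varpi_1.
\]
\end{lemma}

\begin{proof}
The forms $\varpi_u$ are closed and bounded. On $C\times\R$, with second coordinate $t$, consider
\[
\Omega_u:=\varpi_u+d(t\alpha)\qquad\text{and}\qquad\Omega_u':=\varpi_u+dt\wedge\alpha.
\]
The top power of $\Omega_u'$ is $(n+1)\,\varpi_u^{n}\wedge dt\wedge\alpha$, so $\Omega_u'$ is uniformly nondegenerate. The vector field $Z_u'$ defined by $\iota_{Z_u'}\Omega_u'=-\beta_u$ is therefore bounded. It is also invariant under translations in $t$. Fix a constant $T$, independent of $k$ and $u$, such that $|dt(Z_u')|\leq T$.

On $\{|t|<T+2\}$, the difference $\Omega_u-\Omega_u'=t\,d\alpha$ is negligible. For large $k$, it follows that $\Omega_u$ is symplectic there, and that the vector field $Z_u$ defined by $\iota_{Z_u}\Omega_u=-\beta_u$ differs from $Z_u'$ by a negligible term. In particular, $|dt(Z_u)|\leq T+1$ and $[\partial_t,Z_u]$ is negligible.

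Let $\Phi_u$ be the flow of $(Z_u)$ from time $1$ back to time $u$. By the bound on $dt(Z_u)$, it is defined near $C\times\{0\}$ for all $u\in[0,1]$. We have
\[
\frac{d}{du}\Phi_u^{*}\Omega_u=\Phi_u^{*}\big(d\iota_{Z_u}\Omega_u+d\beta_u\big)=0,
\]
so that $\Phi_0^{*}\Omega_0=\Omega_1$.

It remains to see that $\Phi_0(C\times\{0\})$ is a graph. Write $\Phi_u|_{C\times\{0\}}=(\psi_u,G_u)$. The differential of $\Phi_u$ and its inverse have uniformly bounded norms. Since $[\partial_t,Z_u]$ is negligible, Gronwall's inequality gives $d\Phi_u(\partial_t)=\partial_t+o(1)$. Hence $\partial_t$ is uniformly transverse to $\Phi_u(C\times\{0\})$. In other words, $\psi_u$ is a local diffeomorphism and $(d\psi_u)^{-1}$ has uniformly bounded norm.

As $C$ is closed and $\psi_1=\mathrm{Id}$, each $\psi_u$ is a covering map homotopic to the identity, hence a diffeomorphism. We take $\psi:=\psi_0$ and $H:=G_0\circ\psi^{-1}$. The function $H$ is bounded by the chain rule. Restricting $\Phi_0^{*}\Omega_0=\Omega_1$ to $C\times\{0\}$ gives the required identity.
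\end{proof}

Next, we construct an adapted submanifold. It is obtained from the graph of $s$ by making the graph vertical near the zeros of each component $s_i$.

\begin{lemma}\label{lem:isotopy}
There are a constant $r_0>0$ and, for large $k$, a piecewise smooth path of embeddings $j_u:C\to DE$, $0\leq u\leq2$, starting at the zero section, such that:
\begin{enumerate}[i)]
\item the path is generated by bounded vector fields $Y_u$ tangent to $\wt\xi$, defined near $P_u:=j_u(C)$,
\item $TP_u\cap\wt\xi$ is nearly complex at every point,
\item $P_2$ is $r_0$-adapted.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ and $\eta$ be as in Prop.~\ref{prop:sections}. For $0\leq u\leq1$ we put $j_u:=us$. Then $Y_u$ is the vertical vector field defined by $s$, and $ii)$ holds because $\bar\partial s\to0$.

Fix a constant $a$ with $|\nabla_\xi s|\leq a$ for all large $k$, and set
\[
R:=1+\frac{2(1+a)}{\eta},\qquad\epsilon:=\frac{1}{200R},\qquad r_1:=\frac{\eta^{2}}{8|\mathcal{I}|}.
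\]
Choose $r_0\in(0,r_1)$ and a smooth function $\kappa:[0,\infty)\to[0,1]$ such that
\[
\kappa=0\ \text{on }[0,r_0],\qquad\kappa=1\ \text{on }[r_1,\infty),\qquad|2\rho\,\kappa'(\rho)|\leq\epsilon.
\]
A slowly varying function of $\log\rho$ has these properties. For $1\leq u\leq2$, put $\kappa_u:=(2-u)+(u-1)\kappa$. Let $P_u\subset E$ be the zero set of
\[
S_u:=\big(s_i-\kappa_u(\rho_i)v_i\big)_{i\in\mathcal{I}},
\]
which is a section of the pullback of $E$ to its own total space. Note that $P_1$ is the graph of $s$.

Take a point of $P_u$, and let $I:=\{i:\rho_i<r_1\}$. Then $|s_I|\leq|v_I|\leq\eta/2$, while $v_i=s_i$ for $i\notin I$. Hence $|v|^{2}\leq\frac12$, so $P_u$ is a compact subset of $DE$. If $I$ is nonempty, Prop.~\ref{prop:sections} also gives $\sur(\nabla_\xi s_I)\geq\eta/2$. At our point, the derivative $D:=\nabla S_u|_{\wt\xi}$ is within distance $\epsilon$ of the linear map
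\[
D_0:\xi\oplus E\to E,\qquad(w,\dot v)\mapsto\big(\nabla_ws_i-\kappa_u(\rho_i)\dot v_i\big)_{i\in\mathcal{I}}.
\]
To solve $D_0(w,\dot v)=e$, first solve $\nabla_ws_I=e_I$ with $|w|\leq2|e|/\eta$. Then put $\dot v_I=0$, and $\dot v_i=\nabla_ws_i-e_i$ for $i\notin I$. This shows that $\sur(D_0)\geq1/R$, and hence $\sur(D)\geq1/(2R)$. In particular, $P_u$ is a submanifold and $TP_u\cap\wt\xi=\ker D$.

Since $D_0$ is complex linear up to $o(1)$, we have $|D\wt Jw|\leq(2\epsilon+o(1))|w|$ for $w\in\ker D$. For large $k$, this gives
\[
\operatorname{dist}(\wt Jw,\ker D)\leq2R\,(2\epsilon+o(1))|w|\leq\tfrac1{20}|w|,
\]
which is $ii)$.

On the open subset of $DE$ where $\sur(D)>1/(4R)$, define
\[
Y_u:=-D^{*}(DD^{*})^{-1}\partial_uS_u.
\]
This is a bounded vector field tangent to $\wt\xi$, and $\partial_uS_u+\nabla_{Y_u}S_u=0$. So its flow carries $P_1$ diffeomorphically onto $P_u$. This defines $j_u$ for $1\leq u\leq2$, and proves $i)$.

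Finally, on the set $\{\rho_i<r_0\}$, the section $S_2$ does not depend on $v_i$ and its $i$-th component is $s_i$. The first fact gives condition a) for $P_2$. The second gives condition b), because no $n+1$ components of $s$ have a common zero.
\end{proof}

We now combine these results.

\begin{thm}\label{thm:main}
Let $\omega$ be a Hamiltonian structure on a closed oriented manifold $C$. For all large $k$ there is a function $h_k$ such that $\omega+d(h_k\alpha)$ is a stabilizable Hamiltonian structure, and
\[
\|h_k\|_{\mathcal{C}^{l}}=O\big(k^{l/2-1}\big)\qquad\text{for every integer }l\geq0.
\]
Here the norms are taken with respect to a fixed metric on $C$.
\end{thm}

\begin{proof}
Take $r_0$ and $j_u$ from Lemma~\ref{lem:isotopy}, and then $\gamma$, $A^{\pm}$ and $\lambda$ from Prop.~\ref{prop:model}. Put $j_u:=j_2$ for $2\leq u\leq3$, and define
\[
\varpi_u:=\begin{cases}
j_u^{*}\wt\omega&\text{for }0\leq u\leq2,\\
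j_2^{*}\big(\wt\omega-(u-2)d\gamma\big)&\text{for }2\leq u\leq3.
\end{cases}
\]

We check the hypotheses of Lemma~\ref{lem:moser}, with $[0,3]$ as parameter interval. Clearly $\varpi_0=k\omega$. Since the $Y_u$ are bounded, the maps $j_u$ have uniformly bounded derivatives, and they distort lengths of tangent vectors by a uniformly bounded factor. Hence $\partial_u\varpi_u$ has a bounded primitive, namely $j_u^{*}\iota_{Y_u}\wt\omega$ or $-j_2^{*}\gamma$.

By Lemma~\ref{lem:linear}, the form $\varpi_u$ is uniformly nondegenerate on $\ker j_u^{*}\alpha$. Since $\alpha(Y_u)=0$, for $u\leq2$ we have
\[
\partial_u(j_u^{*}\alpha)=j_u^{*}\iota_{Y_u}d\alpha,
\]
which is negligible. So $j_u^{*}\alpha-\alpha$ is negligible, and $\ker j_u^{*}\alpha$ makes an angle $o(1)$ with $\xi$. As $\varpi_u$ is bounded, it is uniformly nondegenerate on $\xi$ for large $k$.

We claim that $j_2^{*}\lambda$ stabilizes $\varpi_3$. Let $X'$ span the kernel of $\varpi_3$, with $\alpha(X')=1$. Then $X'=X+w$, where $w\in\Gamma(\xi)$ is determined by $(\iota_w\varpi_3)|_\xi=-(\iota_X\varpi_3)|_\xi$. In particular, $X'$ is bounded. Because $P_2$ is adapted, Prop.~\ref{prop:model} gives
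\[
\iota_{X'}d(j_2^{*}\lambda)=0.
\]
Because $A^{+}$ and $A^{-}$ are bounded, we also have
\[
(j_2^{*}\lambda)(X')=m\,(j_2^{*}\alpha)(X')+O(1)=m\,(1+o(1))+O(1).
\]
Since $m\to\infty$, this is positive everywhere for large $k$. The claim is proved.

Lemma~\ref{lem:moser} now provides a bounded function $H$ such that $k\omega+d(H\alpha)$ is diffeomorphic to $\varpi_3$, hence stabilizable. Put $h_k:=H/k$. In a box, each derivative with respect to $x$ is $\sqrt{k}$ times a derivative with respect to $y$. Therefore $\|H\|_{\mathcal{C}^{l}}=O(k^{l/2})$, which is the required estimate.
\end{proof}

The Main Theorem follows by taking the graphs of the $h_k$ in the model \eqref{eq:gotay}. Indeed, interpolating between the estimates for $l=1$ and $l=2$ shows that $h_k\to0$ in $\mathcal{C}^{s}$ for every $s<2$.

\section{Implications for stable Hamiltonian topology}\label{sec:four}

We first draw some existence results from Thm.~\ref{thm:main}. We then show that the range $s<2$ cannot be enlarged.

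\subsection{Existence results}

The graphs of $uh_k$, for $0\leq u\leq1$, form an isotopy. This gives the following.

\begin{cor}\label{cor:isotopy}
Every closed coorientable hypersurface in a symplectic manifold can be made stable by a $\mathcal{C}^{1}$-small isotopy. Every Hamiltonian structure can be made stabilizable by a $\mathcal{C}^{0}$-small homotopy through cohomologous Hamiltonian structures.
\end{cor}

McDuff \cite{Mc} proved that a two-form of maximal rank on a closed odd-dimensional manifold is homotopic, through such forms, to a closed one in any prescribed cohomology class. Combining this with Cor.~\ref{cor:isotopy}, we get an $h$-principle.

\begin{cor}
Let $C^{2n+1}$ be a closed oriented manifold, $\sigma$ a two-form of rank $2n$ on $C$, and $c\in H^{2}(C;\R)$. There is a stable Hamiltonian structure $(\omega,\lambda)$ such that $[\omega]=c$ and $\omega$ is homotopic to $\sigma$ through two-forms of rank $2n$.
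\end{cor}

The case $n=1$ is in \cite{CV}. The case $c=0$ follows from the existence of contact structures \cite{BEM}, and rational classes can be reached by combining this with \cite{MNW}.

Stabilizable structures in dimension three are well known to give stationary solutions of the Euler equations, see for instance \cite{CV2}. So Thm.~\ref{thm:main} also has a hydrodynamical consequence.

\begin{cor}
Let $X$ be a nowhere zero vector field on a closed three-manifold, preserving a volume form $\mathrm{vol}$. There are smooth vector fields $X_k$, converging to $X$ in $\mathcal{C}^{s}$ for all $s<1$, each of which is a stationary Euler flow for some metric with volume form $\mathrm{vol}$.
\end{cor}

\begin{proof}
Apply Thm.~\ref{thm:main} to $\omega:=\iota_X\mathrm{vol}$, and define $X_k$ by $\iota_{X_k}\mathrm{vol}=\omega+d(h_k\alpha)$. These vector fields are divergence free, and they converge as stated. Let $\lambda_k$ be a stabilizing form with $\lambda_k(X_k)>0$. Choose a metric for which $X_k^{\flat}=\lambda_k$, and rescale it on $\ker\lambda_k$ so that its volume form is $\mathrm{vol}$. Then
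\[
(\nabla_{X_k}X_k)^{\flat}=\iota_{X_k}d\lambda_k+\tfrac12d|X_k|^{2}=\tfrac12d|X_k|^{2}.
\]
This is the stationary Euler equation with pressure $-\frac12|X_k|^{2}$.
\end{proof}

\subsection{Sharpness of the exponent}

Anosov flows were used to obstruct stability in \cite{CFP}, and normally hyperbolic submanifolds were used for this purpose in \cite{CG}. The next example follows the same ideas.

\begin{prop}
For every $n\geq1$, there is a symplectic manifold of dimension $2n+2$ containing a closed coorientable hypersurface which is not a $\mathcal{C}^{2}$-limit of stable hypersurfaces.
\end{prop}

\begin{proof}
Let $X_N$ be a volume preserving Anosov vector field on a closed connected oriented three-manifold $N$, which is transverse to an embedded torus $S$ and is not orbit equivalent to a suspension. The flow of Bonatti and Langevin \cite{BL} is an example. Such a flow has a dense orbit.

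Put $\omega_N:=\iota_{X_N}\mathrm{vol}$, and let $M$ be the product of the model \eqref{eq:gotay} for $(N,\omega_N)$ with a symplectic torus $\mathbb{T}^{2n-2}$. Choose a function $G:\mathbb{T}^{2n-2}\to(-t_0,t_0)$ which equals $a\sum p_jq_j$ in Darboux coordinates near a point $o$. Consider the hypersurface
\[
C:=\{t=G\}\cong N\times\mathbb{T}^{2n-2}.
\]
Near $N\times\{o\}$, its characteristic vector field is the sum of $X_N$ and the Hamiltonian vector field of $G$, up to terms of second order. For large $a$, the submanifold $N\times\{o\}$ is therefore invariant and normally hyperbolic. If $n=1$, we simply have $C=N$.

Let $(C',\omega')$ be a hypersurface sufficiently $\mathcal{C}^{2}$-close to $C$. Its characteristic vector field is $\mathcal{C}^{1}$-close to that of $C$. Compact normally hyperbolic invariant submanifolds persist under $\mathcal{C}^{1}$-small perturbations, as $\mathcal{C}^{1}$-close submanifolds of class $\mathcal{C}^{1}$ \cite{HPS}. So $C'$ contains an invariant graph over $N$, which we parametrize by $\phi:N\to C'$. The induced vector field $X_N'$ on $N$ is $\mathcal{C}^{1}$-close to $X_N$. It is transverse to $S$, and by structural stability it is orbit equivalent to $X_N$.

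Suppose that $\lambda$ stabilizes $\omega'$. The continuous two-forms $\phi^{*}\omega'$ and $\phi^{*}d\lambda$ are invariant under the flow of $X_N'$, and both contain $X_N'$ in their kernel. The first is nowhere zero, being close to $\omega_N$. Hence $\phi^{*}d\lambda=c\,\phi^{*}\omega'$ for a continuous invariant function $c$. This function is constant, because there is a dense orbit. Since $\int_S\phi^{*}\omega'\neq0$, Stokes' theorem gives $c=0$.

So $\phi^{*}\lambda$ is a continuous one-form, closed in the sense of distributions, and nowhere zero on $X_N'$. Approximate it uniformly by a smooth closed form with rational periods. This yields a fibration $N\to S^{1}$ transverse to $X_N'$. Hence $X_N'$ is orbit equivalent to a suspension, which is a contradiction.
\end{proof}

\section{Appendix}

Here we prove Prop.~\ref{prop:sections}. In a box, a section can be viewed as a family of sections over the slices $\{\tau=\text{const}\}$, so we follow the one-parameter argument of Auroux \cite{Au97}. As in \cite{IMP}, we also need to control derivatives with respect to the parameter.

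\subsection{The local transversality theorem}

Let $B_r\subset\CC^{n}$ be the closed ball of radius $r$. We rely on the following result, for which see \cite[Thm.~12]{D99} and \cite{Au02}. The one-parameter statements for $r=1$ and $r=n+1$ appeared in \cite{Au97} and \cite{Au00}.

\begin{thm}[Donaldson, Auroux]\label{thm:sard}
There is an integer $p$, depending only on $n$, with the following property. Let $1\leq r\leq n+1$ and $0<\delta<\frac14$. Let $f_\tau:B_2\to\CC^{r}$ be holomorphic maps with $|f_\tau|\leq1$, depending continuously on $\tau\in[a',b']$. Then there is a continuous path $w:[a',b']\to\CC^{r}$ with $|w|\leq\delta$ such that
\[
|f_\tau-w(\tau)|+\sur(df_\tau)\geq\delta\,(\log\delta^{-1})^{-p}\qquad\text{on }B_1,\ \text{for all }\tau.
\]
\end{thm}

By compactness, the path can be taken from a finite list.

\begin{lemma}\label{lem:finite}
Fix $r$ and $\delta$ as above, and a constant $b>0$. There are $\epsilon>0$ and a finite set $\mathcal{W}$ of smooth paths $w:\R\to\CC^{r}$, with $|w|\leq\delta$, such that the following holds. If a smooth map $f(z,\tau):B_2\times[a',b']\to\CC^{r}$ satisfies
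\[
|f|\leq1,\qquad\|f\|_{\mathcal{C}^{2}}\leq b,\qquad|\bar\partial_zf|\leq\epsilon,
\]
then for some $w\in\mathcal{W}$ we have
\begin{equation}\label{eq:local}
|f-w|+\sur(d_zf)>\tfrac12\delta\,(\log\delta^{-1})^{-p}\qquad\text{on }B_1\times[a',b'].
\end{equation}
\end{lemma}

\begin{proof}
The maps satisfying the first two inequalities have compact closure $\mathcal{K}$ in $\mathcal{C}^{1}$. Each smooth path $w$ with $|w|\leq\delta$ defines an open subset of $\mathcal{K}$, by the condition \eqref{eq:local}. By Thm.~\ref{thm:sard} and smoothing of the path, these open sets cover the compact set $\{f\in\mathcal{K}:\bar\partial_zf=0\}$. Take a finite subcover. The function $f\mapsto\sup|\bar\partial_zf|$ is continuous and positive on the compact complement of its union, so it has a positive lower bound there.
\end{proof}

\subsection{The proof of Prop.~\ref{prop:sections}}

Put $\|s\|:=\sup(|s|+|\nabla_\xi s|)$, so that
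\begin{equation}\label{eq:lipschitz}
|\tv(s)-\tv(s')|\leq\|s-s'\|.
\end{equation}
Note that this norm does not involve the derivative along $X$.

\begin{lemma}\label{lem:step}
Let $I\subset\mathcal{I}$ with $1\leq|I|\leq n+1$, and let $K\subset U$ be as in \S\ref{subsec:rescale}. Given an admissible section $s$ of $E_I$ and $\epsilon>0$, there are an admissible section $s'$ and a constant $\eta'>0$ such that, for large $k$, we have $\|s'-s\|\leq\epsilon$ and $\tv(s')\geq\eta'$ on $K$.
\end{lemma}

\begin{proof}
We trivialize each summand of $E_I$ over $U$ as in Lemma~\ref{lem:bundles}, and we identify $\xi$ with $\R^{2n}$ by projecting along $X$. Choose linear isomorphisms $Q(x,\tau):\CC^{n}\to\R^{2n}$, smooth on the closure of $U$, which take the standard symplectic and complex structures to $\omega_0$ and $J(x,\tau)$. For $q\in\sqrt{k}B$, put
\[
z_q:=Q(q/\sqrt{k},\tau)^{-1}(y-q),\qquad\sigma_q:=e^{-|z_q|^{2}/4}\,e_q.
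\]
Below, $c$ and $c'$ denote positive constants which may change from line to line. They depend only on $s$ and on the fixed data in the box.

By \eqref{eq:frame}, every iterated covariant derivative of $\sigma_q$ is $O(e^{-c|y-q|^{2}})$. Along the slices $\{\tau=\text{const}\}$, we have
\[
\nabla\sigma_q=\big(-\tfrac12\,\bar z_q\cdot dz_q-ib^{\pm}\big)\sigma_q.
\]
The angle between $\xi$ and the slices is $O(k^{-1/2})$, and
\[
J(y/\sqrt{k},\tau)-J(q/\sqrt{k},\tau)=O\big(k^{-1/2}|y-q|\big).
\]
Hence $|\bar\partial\sigma_q|\leq o(1)\,e^{-c|y-q|^{2}}$. All these estimates are uniform in $q$.

Fix a lattice $\Lambda\subset\R^{2n}$, independent of $k$, and let $\Lambda_k$ consist of its points within distance $1$ of $\sqrt{k}B'$. We take $\Lambda$ so fine that the sets
\[
K_q:=\{|z_q|\leq1,\ \tau\in[a',b']\},\qquad q\in\Lambda_k,
\]
cover $K$. Also fix a function $\varphi\in C_c^{\infty}(U)$ which equals $1$ near $K$. For large $k$, it equals $1$ near each of the sets $\{|z_q|\leq2,\ \tau\in[a',b']\}$.

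Suppose that $w_q:\R\to\CC^{I}$ are smooth paths with $|w_q|\leq\delta$, taken from a finite set independent of $k$. Both $d\varphi$ and $d\tau$ are $O(k^{-1/2})$ on $\xi$. Summing the Gaussian estimates over any subset of $\Lambda_k$, we see that
\begin{equation}\label{eq:sum}
\varphi\sum_qw_q(\tau)\sigma_q\ \text{ is admissible, and }\ \Big\|\varphi\sum_qw_q(\tau)\sigma_q\Big\|\leq c'\delta\ \text{ for large }k.
\end{equation}
The finite set affects how large $k$ must be, but it does not affect $c'$.

Let $D\geq2$ be an integer, to be fixed below. Split $\Lambda_k$ into its residue classes modulo $D\Lambda$, which we call $\Lambda^{1},\ldots,\Lambda^{D^{2n}}$. Put $\delta_j:=e^{-jD}$, and fix a constant $A$ such that $A\geq e\,(1+\sup|s|)$ for large $k$. Starting from $s^{0}:=s$, we will define admissible sections
\[
s^{j}:=s^{j-1}-A\,\varphi\sum_{q\in\Lambda^{j}}w_q(\tau)\sigma_q,\qquad|w_q|\leq\delta_j.
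\]
By \eqref{eq:sum}, these satisfy $\|s^{j}-s\|\leq c'e^{-D}$. We require $D$ to be so large that this is at most $\min(1,\epsilon)$.

Assume that $s^{j-1}$ has been constructed. For $q\in\Lambda^{j}$, consider the componentwise quotient
\[
f_q:=s^{j-1}/(A\sigma_q),
\]
as a function of $(z_q,\tau)\in B_2\times[a',b']$. Since $|\sigma_q|\geq e^{-1}$ there, we have $|f_q|\leq1$. Admissibility of $s^{j-1}$ and the estimates for $\sigma_q$ show that the $f_q$ are bounded in $\mathcal{C}^{2}$ and that $\bar\partial_zf_q\to0$, uniformly in $q$. For large $k$, Lemma~\ref{lem:finite} with $\delta=\delta_j$ provides paths $w_q$ satisfying \eqref{eq:local}, taken from a finite set independent of $k$. This defines $s^{j}$.

Let $s'$ be the last section in this sequence. We estimate $\tv(s')$ on $K_q$, for $q\in\Lambda^{j}$. We have
\[
s^{j-1}-Aw_q\sigma_q=A\sigma_q\,(f_q-w_q).
\]
On $K_q$, the quantities $|\sigma_q|^{-1}$ and $|\nabla_\xi\sigma_q|$ are at most $c'$. So \eqref{eq:local} and the Leibniz rule give, for large $k$,
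\[
\tv\big(s^{j-1}-Aw_q\sigma_q\big)\geq c\,\delta_j\,(jD)^{-p}\geq c\,\delta_j\,D^{-(2n+1)p}\qquad\text{on }K_q.
\]
The other points of $\Lambda^{j}$ are at distance at least $cD$ from $q$, so their terms change $\tv$ on $K_q$ by at most $c'\delta_je^{-cD^{2}}$. By \eqref{eq:lipschitz} and \eqref{eq:sum}, the later steps change it by at most $c'\delta_je^{-D}$. Therefore
\[
\tv(s')\geq\delta_j\Big(c\,D^{-(2n+1)p}-c'e^{-cD^{2}}-c'e^{-D}\Big)\qquad\text{on }K_q.
\]
The constants do not depend on $D$, so we can fix $D$ such that the expression in brackets is positive. There are then finitely many steps, and the sets $K_q$ cover $K$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:sections}]
Start with $s=0$. Apply Lemma~\ref{lem:step} to the component $s_I$, successively for each of the finitely many pairs $(I,K)$ with $1\leq|I|\leq n+1$. At each step, take $\epsilon$ smaller than half of every lower bound in force at that stage. By \eqref{eq:lipschitz}, all these bounds stay positive.

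We end up with an admissible section such that $\tv(s_I)\geq\eta>0$ on $C$ whenever $1\leq|I|\leq n+1$. For $|I|=n+1$, this says that $|s_I|\geq\eta$, so the bound also holds for larger sets $I$. Multiplying $s$ and $\eta$ by a small constant gives $|s|\leq\frac12$ and $\eta<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au97} D. Auroux, \textit{Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. \textbf{7}, p. 971-995, 1997.

\bibitem{Au00} D. Auroux, \textit{Symplectic 4-manifolds as branched coverings of $\mathbb{CP}^2$}, Invent. Math. \textbf{139}, p. 551-602, 2000.

\bibitem{Au02} D. Auroux, \textit{A remark about Donaldson's construction of symplectic submanifolds}, J. Symplectic Geom. \textbf{1}, p. 647-658, 2002.

\bibitem{BL} C. Bonatti and R. Langevin, \textit{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergod. Theory Dyn. Syst. \textbf{14}, p. 633-643, 1994.

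\bibitem{BEM} M.S. Borman, Y. Eliashberg and E. Murphy, \textit{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215}, p. 281-361, 2015.

\bibitem{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \textit{Compactness results in symplectic field theory}, Geom. Topol. \textbf{7}, p. 799-888, 2003.

\bibitem{Ca} R. Cardona, \textit{Stability is not open or generic in symplectic four-manifolds}, arXiv preprint, 2023.

\bibitem{CG} R. Cardona and F. Gironella, \textit{Non-density results in high dimensional stable Hamiltonian topology}, arXiv preprint, 2024.

\bibitem{CFP} K. Cieliebak, U. Frauenfelder and G.P. Paternain, \textit{Stability is not open}, Ann. Inst. Fourier \textbf{60}, p. 2449-2459, 2010.

\bibitem{CM} K. Cieliebak and K. Mohnke, \textit{Compactness for punctured holomorphic curves}, J. Symplectic Geom. \textbf{3}, p. 589-654, 2005.

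\bibitem{CV} K. Cieliebak and E. Volkov, \textit{First steps in stable Hamiltonian topology}, J. Eur. Math. Soc. \textbf{17}, p. 321-404, 2015.

\bibitem{CV2} K. Cieliebak and E. Volkov, \textit{A note on the stationary Euler equations of hydrodynamics}, Ergod. Theory Dyn. Syst. \textbf{37}, p. 454-480, 2017.

\bibitem{D96} S.K. Donaldson, \textit{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44}, p. 666-705, 1996.

\bibitem{D99} S.K. Donaldson, \textit{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53}, p. 205-236, 1999.

\bibitem{Ge} S. Geudens, \textit{On deformations of coisotropic submanifolds with fixed characteristic foliation}, arXiv preprint, 2022.

\bibitem{Gi} E. Giroux, \textit{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing), Vol. II, p. 405-414, 2002.

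\bibitem{Go} M.J. Gotay, \textit{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. \textbf{84}, p. 111-114, 1982.

\bibitem{HPS} M.W. Hirsch, C.C. Pugh and M. Shub, \textit{Invariant Manifolds}, Lecture Notes in Mathematics, Volume 583, Springer, 1977.

\bibitem{HZ} H. Hofer and E. Zehnder, \textit{Symplectic Invariants and Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem{IM} A. Ibort and D. Mart\'inez Torres, \textit{Lefschetz pencil structures for 2-calibrated manifolds}, C. R. Math. Acad. Sci. Paris \textbf{339}, p. 215-218, 2004.

\bibitem{IMP} A. Ibort, D. Mart\'inez Torres and F. Presas, \textit{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. \textbf{56}, p. 235-283, 2000.

\bibitem{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \textit{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192}, p. 287-373, 2013.

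\bibitem{Mc} D. McDuff, \textit{Applications of convex integration to symplectic and contact geometry}, Ann. Inst. Fourier \textbf{37}, p. 107-133, 1987.

\end{thebibliography}
\end{document}
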